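\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbQ}{{\mathbb Q}}
\newcommand{\bfH}{{\mathbf H}}
\newcommand{\bfM}{{\mathbf M}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\hG}{\widehat\Gamma}
\newcommand{\bs}{\backslash}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Homeo}{\operatorname{Homeo}}
\newcommand{\ACommen}{\operatorname{AbCom}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\sep}{\operatorname{sep}}
\newcommand{\wid}{\operatorname{wd}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
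\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Arithmeticity and abstract commensurators]{Arithmeticity and abstract commensurators of relatively hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a finitely generated relatively hyperbolic group whose Bowditch boundary is connected and has no local cut points. We prove that, modulo a finite normal subgroup, $\Gamma$ is a lattice in a locally compact group in which its type-preserving abstract commensurator is dense. Either this group is totally disconnected, or $\Gamma$ is an arithmetic lattice of rank one. Among such groups with bounded torsion, the non-uniform arithmetic lattices are exactly those whose commensurations are not uniform quasi-isometries. Combined with the recently announced solution of the Hilbert--Smith conjecture, this shows that a finite-volume manifold of pinched negative curvature and dimension at least three is homotopy equivalent to an arithmetic manifold if and only if its fundamental group has infinite index in its abstract commensurator.
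\end{abstract}

\maketitle

\section{Introduction and Statement of the main results}

Arithmetic manifolds can be recognized by the symmetries of their finite covers. Margulis proved that a lattice in a simple Lie group is arithmetic exactly when it has infinite index in its commensurator \cite{Margulis}. Outside dimension two, Mostow--Prasad rigidity \cite{Prasad} turns this into a statement about the abstract group, because every isomorphism between subgroups of finite index comes from an isometry.

The criterion has been carried beyond symmetric spaces in two settings. Farb and Weinberger \cite{FW} treat isometries between finite covers of closed aspherical manifolds. Hao \cite{Hao} treats groups acting on hyperbolic spaces with finite Bowen--Margulis--Sullivan measure, and commensurations that preserve the orbit metric up to a bounded error. In both settings the commensurations are assumed to preserve a geometric structure, and that structure provides the locally compact group in which the argument takes place.

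In this paper we construct the locally compact group when no invariant structure is given. Our main concern is the non-cocompact case, whose model is a finite-volume manifold of variable negative curvature with cusps.

Let $\Gamma$ be a finitely generated group that is hyperbolic relative to a finite, possibly empty, collection $\cP$ of infinite proper subgroups. Let $Z$ be the Bowditch boundary of $(\Gamma,\cP)$ \cite{Bow12}. A point $z\in Z$ is a \textbf{local cut point} if $U\setminus\{z\}$ is disconnected for some connected open neighborhood $U$ of $z$.

\begin{defn}
The pair $(\Gamma,\cP)$ is \textbf{rigid} if $Z$ is connected, has more than one point, and has no local cut point.
\end{defn}

\begin{example}
The fundamental group of a complete finite-volume manifold of pinched negative curvature and dimension $n\geq3$ is rigid relative to its cusp subgroups, since $Z=S^{n-1}$. More generally, a non-elementary pair with one-ended peripheral subgroups is rigid unless $Z$ is a circle or $\Gamma$ splits over a finite, two-ended or parabolic subgroup \cite{Bow98,Bow12,DH,Haulmark,HH}.
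\end{example}

The kernel of the action of $\Gamma$ on $Z$ is finite. We divide by it and assume from now on that the action is faithful.

A \textbf{commensuration} of $\Gamma$ is an isomorphism $\varphi:\Gamma_1\to\Gamma_2$ between subgroups of finite index. It is \textbf{type-preserving} if it carries the maximal parabolic subgroups of $\Gamma_1$ onto those of $\Gamma_2$. Identifying commensurations that agree on a subgroup of finite index gives the \textbf{abstract commensurator} $\ACommen(\Gamma)$. The type-preserving ones form a subgroup $\ACommen(\Gamma,\cP)$, which contains $\Gamma$ and acts faithfully on $Z$.

We call $(\Gamma,\cP)$ \textbf{arithmetic} if there are a rank-one symmetric space $\bfH$ of noncompact type and a homeomorphism $Z\to\partial\bfH$ that conjugates $\Gamma$ onto an arithmetic lattice in $\Isom(\bfH)$. This lattice is non-uniform exactly when $\cP\neq\emptyset$.

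Our first theorem replaces both Mostow--Prasad rigidity and Margulis's criterion.

\begin{mthm}\label{T:main}
Let $(\Gamma,\cP)$ be rigid, and let $L$ be the closure of $\ACommen(\Gamma,\cP)$ in $\Homeo(Z)$. Then $L$ is locally compact and $\Gamma$ is a lattice in $L$. Exactly one of the following holds:
\begin{enumerate}
\item $\Gamma$ has finite index in $\ACommen(\Gamma,\cP)$;
\item $L$ is nondiscrete and totally disconnected;
\item $(\Gamma,\cP)$ is arithmetic, and $\Isom(\bfH)^\circ\leq L\leq\Isom(\bfH)$.
\end{enumerate}
\end{mthm}

The group need not be finitely presented or residually finite, and the peripheral subgroups may have any growth. Case (2) occurs for lattices in right-angled hyperbolic buildings \cite{Haglund}.

Cusps lead to an arithmeticity criterion with no totally disconnected alternative, for which one commensuration is enough. An element $a\in\Gamma$ is \textbf{undistorted} if its stable word length $\lim_j|a^j|/j$ is positive.

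\begin{mthm}\label{T:cusp}
Let $(\Gamma,\cP)$ be rigid, and suppose that the finite subgroups of $\Gamma$ have bounded order. The following are equivalent:
\begin{enumerate}
\item $(\Gamma,\cP)$ is arithmetic and $\cP\neq\emptyset$;
\item there are a type-preserving commensuration $\varphi$, an undistorted element $a\in\Gamma$ and integers $0<m<n$ with $\varphi(a^m)=a^n$;
\item there is no constant $K$ such that every type-preserving commensuration $\varphi$ admits a $\varphi$-equivariant $(K,K)$-quasi-isometry $\Gamma\to\Gamma$ for the word metric.
\end{enumerate}
\end{mthm}

Rigidity cannot be omitted: Dehn twists show that a closed surface group satisfies (3) but not (1).

\subsection{Manifolds and the Hilbert--Smith conjecture}
The Hilbert--Smith conjecture states that a locally compact second-countable group acting faithfully and continuously on a connected topological manifold is a Lie group. It is classical in dimension two \cite{MZ} and due to Pardon in dimension three \cite{Pardon}. A proof in every dimension is given in the recent preprint \cite{OpenAI}. We use that preprint only in the next theorem, and only when the boundary has dimension at least four.

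\begin{mthm}\label{T:manifold}
\leavevmode
\begin{enumerate}
\item If $Z$ is a sphere of dimension at least two, then $[\ACommen(\Gamma,\cP):\Gamma]=\infty$ if and only if $(\Gamma,\cP)$ is arithmetic.
\item Let $M$ be a complete finite-volume Riemannian manifold of pinched negative curvature and dimension at least three. Then
\[
[\ACommen(\pi_1M):\pi_1M]=\infty
\]
if and only if $M$ is homotopy equivalent to an arithmetic locally symmetric manifold of rank one.
\end{enumerate}
\end{mthm}

\subsection{Earlier work}
The closest result is due to Lazarovich, Krishna and Mj \cite{LKM}. They show that the commensurations of a rigid, residually finite hyperbolic group have bounded distortion on average, and they conjecture a uniform bound. That conjecture is the case $\cP=\emptyset$ of Theorem~\ref{T:cusp}; see Remark~\ref{R:kernel}. From their work we take the idea of minimizing total edge length and studying the resulting cuts, which they connect with work of Delzant. Our estimate for these cuts is different, and uses a variant of the ``magic lemma'' of Benjamini and Schramm \cite{BS}. The equality of indices in Proposition~\ref{P:tight} was proved without rigidity, for torsion-free groups with peripheral subgroups of type $F$, in \cite{LRS}.

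Lemma~\ref{L:rho} follows Gerasimov's construction of the Floyd map \cite{Gerasimov}. Lemma~\ref{L:capacity} is a form of the principle that continua have positive capacity; compare \cite{BK}. The last step of Theorem~\ref{T:lattice} is Weil's converse to Haar's theorem. Once the lattice embedding is available, we analyze it along the lines of \cite{BFS,Hao}.

The central point of the proof is that the finite orbits $\Gamma g\Gamma/\Gamma\subset\Homeo(Z)/\Gamma$, for $g$ in the commensurator, lose no mass at infinity. For a non-uniform arithmetic lattice these are the Hecke orbits, and their union is dense. So they cannot all be confined to a compact set, and we must estimate how much of each orbit lies in the cusps.

Section~\ref{S:pre} fixes notation. Section~\ref{S:average} bounds the average distortion of a commensuration, first in the thick part and then at the cusps. Section~\ref{S:lattice} deduces that $\Gamma$ is a lattice in $L$. Section~\ref{S:structure} describes $L$, and Section~\ref{S:proofs} completes the proofs.

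\section{Preliminaries}\label{S:pre}

\subsection{Standing assumptions and the boundary}
Throughout, $(\Gamma,\cP)$ is rigid and $\cP=\{P_1,\dots,P_k\}$. The space $Z$ is compact and metrizable, and it is locally connected by \cite{DH}. Each $P_i$ is finitely generated and undistorted \cite{Osin}. It fixes a point $\xi_i\in Z$ and acts properly and cocompactly on $Z\setminus\{\xi_i\}$. The points $x\xi_i$, $x\in\Gamma$, are \textbf{parabolic}, and all other points are \textbf{conical}.

The group $\Gamma$ acts properly on the space of distinct triples of $Z$. Fixed pairs of loxodromic elements are dense in $Z\times Z$. Hence every subgroup of finite index has the \textbf{compression property}: it can move any proper closed subset of $Z$ into any nonempty open subset.

\begin{lemma}\label{L:topology}
A closed set $\Sigma\subset Z$ with at most one accumulation point has connected complement. Each $P_i$ is one-ended.
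\end{lemma}

\begin{proof}
Choose $z$ such that $\Sigma\setminus\{z\}$ is closed and discrete in the connected space $Z\setminus\{z\}$; we may take $z\in\Sigma$ unless $\Sigma$ is empty. Every point has arbitrarily small connected punctured neighborhoods. So a locally constant function on $Z\setminus\Sigma$ extends to one on $Z\setminus\{z\}$, and is constant.

For the same reason, $Z\setminus\{\xi_i\}$ is a connected, locally connected, locally compact space with one end. A group acting properly and cocompactly on such a space is one-ended; see \cite{Haulmark}.
\end{proof}

\subsection{The cusped space}
Let $S$ be a finite symmetric generating set of $\Gamma$ such that $1\in S$ and $S\cap P_i$ generates $P_i$. The \textbf{cusped space} $X$ is obtained from the Cayley graph by attaching a combinatorial horoball to every coset $xP_i$ \cite{GM}. It is a locally finite hyperbolic graph with boundary $Z$. We identify $X$ with its vertex set, so that $\Gamma\subset X$ is the set of vertices of depth zero. Adding six loxodromic elements to $S$, we may assume that $S$ contains $S_0=\{a_1^{\pm1},a_2^{\pm1},a_3^{\pm1}\}$, where $a_1,a_2,a_3$ freely generate a subgroup that is quasi-isometrically embedded in $X$.

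Write $d_X$ for the graph metric, $[a,b]$ for any geodesic from $a$ to $b$, and $(a|b)_o$ for the Gromov product. Fix $\delta\geq1$ such that $(a|c)_o\geq\min\{(a|b)_o,(b|c)_o\}-\delta$. The letter $C$ denotes constants that depend only on these data and on any parameters displayed.

Fix a visual metric $d$ on the compactification $\bar X=X\cup Z$, and put $d_y(a,b)=d(y^{-1}a,y^{-1}b)$ for $y\in\Gamma$. Thus, for some $\epsilon>0$,
\begin{equation}\label{E:visual}
C^{-1}e^{-\epsilon d_X(y,[a,b])}\leq d_y(a,b)\leq Ce^{-\epsilon d_X(y,[a,b])}\qquad(a\neq b\in\bar X).
\end{equation}
Balls and diameters refer to $d$ unless stated otherwise. Let $\hG=\Gamma\cup Z$, which is the closure of $\Gamma$ in $\bar X$. We use the following standard facts.

\begin{enumerate}
\item[(X1)] If $\gamma_j\to z\in Z$ and $\gamma_j^{-1}\to z^-$, then the maps $\gamma_j$ converge to $z$ uniformly on compact subsets of $\bar X\setminus\{z^-\}$.
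\item[(X2)] The horoball over $xP_i$ has a single limit point, its center $x\xi_i$. Each of its vertices of positive depth is joined to the center by a geodesic ray that misses $\Gamma$. For each $r>0$, only finitely many horoballs have diameter at least $r$.
\item[(X3)] For every geodesic segment or ray $I$,
\[
\#\{y\in\Gamma: d_X(y,I)\leq D\}\leq C(D)\,(1+|I\cap\Gamma|).
\]
\item[(X4)] There is $c_0>0$ such that each conical point $z$ is the limit of a sequence $\gamma_j\in\Gamma$ with $\gamma_j^{-1}z\to z^+$, $\gamma_j^{-1}\to z^-$ and $d(z^+,z^-)\geq4c_0$.
\end{enumerate}
For (X3), note that a geodesic in a horoball is uniformly close to two vertical segments joined by a short horizontal one \cite[Lemma 3.10]{GM}, so it has boundedly many vertices of depth at most $D$. For (X4), take the $\gamma_j$ on a ray from $1$ to $z$ and apply \eqref{E:visual}.

\subsection{A counting function}
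For $a,b\in\bar X$ and $r>0$, set
\[
\ell_r(a,b)=\#\{y\in\Gamma: d_y(a,b)\geq r\}.
\]
Clearly $\ell_{2r}(a,c)\leq\ell_r(a,b)+\ell_r(b,c)$. By \eqref{E:visual} and (X3),
\begin{equation}\label{E:ell}
\ell_r(a,b)\leq C(r)\,(1+|[a,b]\cap\Gamma|)\qquad(a\in X,\ b\in\bar X).
\end{equation}
In particular, $\ell_r(a,b)$ is finite when each of $a,b$ is a vertex or a parabolic point.

\begin{lemma}\label{L:rho}
There are a metric $\rho$ inducing the topology of $\hG$ and constants $p>1$, $r_0>0$ such that
\[
\sum_{y\in\Gamma}\rho(y^{-1}a,y^{-1}b)^p\leq C\,\ell_{r_0}(a,b)\qquad(a,b\in\hG).
\]
\end{lemma}

\begin{proof}
A geodesic joining distinct points of $\hG$ meets $\Gamma$. So there is $r_0>0$ with $\ell_{2r_0}(a,b)\geq1$ whenever $a\neq b$. The sets
\[
V_n=\{(a,b)\in\hG\times\hG: d_y(a,b)\leq r_0\text{ for all }y\in S^n\}
\]
are therefore closed symmetric neighborhoods of the diagonal that decrease to it. By compactness, $V_m\subset\{d\leq r_0/3\}$ for some $m\geq1$. Translating this inclusion by elements of $S^n$ gives $V_{n+m}\circ V_{n+m}\circ V_{n+m}\subset V_n$. Frink's metrization lemma \cite[Lemma 6.12]{Kelley} yields a compatible metric $\rho$ with $\rho\leq C2^{-n/m}$ on $V_n$.

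Let $a\neq b$ and $Q=\{y:d_y(a,b)\geq r_0\}$. At most $|Q||S|^n$ elements $y$ lie at word distance $n$ from $Q$, and for $n\geq1$ they satisfy $(y^{-1}a,y^{-1}b)\in V_{n-1}$. Any $p$ with $2^{p/m}>|S|$ works.
\end{proof}

\subsection{The commensurator}
Let $\Lambda$ be the commensurator of $\Gamma$ in $\Homeo(Z)$. The Bowditch boundary depends only on the group and its peripheral structure \cite[Theorem 9.4]{Bow12}. Hence every type-preserving commensuration is conjugation by an element of $\Lambda$. This element is unique, since it is determined on the attracting points of loxodromic elements. Conversely, elements of $\Lambda$ preserve the set of parabolic points and induce type-preserving commensurations. We may thus identify
\[
\Lambda=\ACommen(\Gamma,\cP).
\]
This group is countable. Its closure $L$ is a Polish group in which $\Gamma$ is discrete.

For $g\in\Lambda$, put
\[
\Gamma_g=\Gamma\cap g^{-1}\Gamma g,\qquad n(g)=[\Gamma:\Gamma_g],\qquad\Delta(g)=\frac{n(g)}{n(g^{-1})}.
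\]
The map $\Delta$ is the usual modular homomorphism. The double coset $\Gamma g\Gamma$ is the union of the $n(g^{-1})$ cosets $y^{-1}g\Gamma$, $y\in\Gamma_{g^{-1}}\bs\Gamma$. It is also the union of $n(g)$ cosets of the form $\Gamma h$.

A map $f$ is \textbf{$g$-equivariant} if $f(\gamma v)=(g\gamma g^{-1})f(v)$ for $\gamma\in\Gamma_g$. Suppose that $\Gamma_g$ acts freely on a set $\cE$, and that $\Theta:\cE\times\Gamma\to[0,\infty]$ is invariant under $\gamma\cdot(e,y)=(\gamma e,g\gamma g^{-1}y)$. Summing over the orbits in two ways gives
\begin{equation}\label{E:transport}
\sum_{e\in\Gamma_g\bs\cE}\ \sum_{y\in\Gamma}\Theta(e,y)=\sum_{y\in\Gamma_{g^{-1}}\bs\Gamma}\ \sum_{e\in\cE}\Theta(e,y).
\end{equation}

\section{Commensurations have bounded average distortion}\label{S:average}

Let $Y$ be the bipartite graph with vertex set $\Gamma\times\{0,1\}$ and edge set $\cE=\Gamma\times S$, where $e=(x,s)$ joins $e^-=(x,0)$ to $e^+=(xs,1)$. Call $e$ \textbf{heavy} if $s\in S_0$. Each vertex has six heavy neighbors. The heavy edges form disjoint $6$-regular trees, each of which projects to a quasi-isometrically embedded tree in $X$.

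\subsection{Cuts}
A \textbf{cut} is a nonempty proper set $W$ of vertices of $Y$ such that every vertex of $Y$ has at least three heavy neighbors on its own side of the partition $\{W,W^c\}$. For any set of vertices $W$, let $\partial W$ be the set of $x\in\Gamma$ such that some edge $(x,s)$ has exactly one end in $W$.

\begin{lemma}\label{L:cut}
If $W$ is a cut, then the limit set $\Sigma\subset Z$ of $\partial W$ has at least two accumulation points.
\end{lemma}

\begin{proof}
Let $Z_0$ and $Z_1$ be the limit sets of the projections of $W$ and $W^c$ to $\Gamma$. They are closed and cover $Z$. Each side of the cut contains a trivalent tree of heavy edges, so both sets are uncountable.

We claim that $Z_0\cap Z_1\subset\Sigma$. Let $x_j,x_j'\to z$ be projections of vertices on opposite sides, and let $U$ be a neighborhood of $z$ in $\bar X$. By \eqref{E:visual}, the sets $[x_j,x_j']$ converge to $z$. Replace each excursion of $[x_j,x_j']$ into a horoball by a path in the corresponding coset. By (X2), for large $j$ every horoball that meets $[x_j,x_j']$ and is not centered at $z$ lies in $U$. If a horoball is centered at $z$, then all but finitely many points of its coset lie in $U$. Since the coset is one-ended, the replacement path can again be taken in $U$ for large $j$.

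Thus $x_j$ and $x_j'$ are joined by a path of the Cayley graph inside $U$. As $1\in S$, this path lifts to a path in $Y$ between the two given vertices. Hence $U$ meets $\partial W$, which proves the claim.

If $\Sigma$ had at most one accumulation point, it would be countable. The sets $Z_0\setminus\Sigma$ and $Z_1\setminus\Sigma$ would then disconnect $Z\setminus\Sigma$, contrary to Lemma~\ref{L:topology}.
\end{proof}

The next lemma says that a finite set can look like $\partial W$ from only a few points.

\begin{lemma}\label{L:branch}
For every $c>0$ there is an integer $m=m(c)$ with the following property. Let $U_1,\dots,U_{2m}\subset\bar X$ have pairwise disjoint closures, with $d(U_i,U_j)\geq c$ for $i\leq m<j$. Then for every $\eta>0$ there is $M$ such that every finite $A\subset\Gamma$ satisfies
\[
\#\{x\in\Gamma:|A\cap xU_i|\geq M\text{ for all }i\}\leq\eta|A|.
\]
\end{lemma}

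\begin{proof}
Choose $D$ such that $d_x(a,b)\geq c/2$ implies $d_X(x,[a,b])\leq D$. Let $m$ exceed the number of vertices of $X$ within $d_X$-distance $D$ of $1$. Fix a spanning tree of $X$, rooted at $1$, in which the paths from the root are geodesics.

Let $B\subset\Gamma$ be finite, and suppose that $x\in\Gamma$ is such that $B\cap xU_i$ contains a point $b_i$ for every $i$. The inequality $d_x(1,b_i)\geq c/2$ holds for all $i\leq m$ or for all $i>m$. So the tree paths from the root to two of these points, say $b_i$ and $b_j$, pass through a common vertex $q$ with $d_X(x,q)\leq D$. Let $q'$ be their last common vertex. Then
\[
d_X(q,q')\leq(b_i|b_j)_q\leq D+d_X(x,[b_i,b_j]).
\]
The right side is bounded in terms of the sets $U_i$, by \eqref{E:visual}. At most $|B|$ vertices of a rooted tree are last common vertices for pairs of distinct points of $B$. Hence there are at most $C_1|B|$ such elements $x$, where $C_1$ depends only on the $U_i$.

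Now let $B$ be the random subset of $A$ that contains each point independently with probability $\theta=\min\{1,\eta/(2C_1)\}$. Choose $M$ with $2m(1-\theta)^M\leq1/2$. For each $x$ counted in the statement, $B$ meets every $xU_i$ with probability at least $1/2$. Taking expectations, the number of such $x$ is at most $2C_1\theta|A|\leq\eta|A|$.
\end{proof}

\subsection{The thick part}
Fix an integer $c_1>8\delta$.

\begin{lemma}\label{L:balanced}
For every $g\in\Lambda$ there is a $g$-equivariant map $f$ from the vertices of $Y$ to $X$ with the following property. For every vertex $v$ and every $q\in X$, at most three heavy neighbors $v'$ of $v$ satisfy $(f(v')|q)_{f(v)}\geq c_1$.
\end{lemma}

\begin{proof}
Give heavy edges the weight $|S|$ and all other edges the weight $1$. Choose a $g$-equivariant map $f$ that minimizes the weighted sum of $d_X(f(e^-),f(e^+))$ over $e\in\Gamma_g\bs\cE$. This sum is a nonnegative integer, so the minimum exists.

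Suppose that four heavy neighbors of $v$ satisfy the inequality. Move $f(v)$ a distance $c_1$ along $[f(v),q]$, and change $f$ equivariantly on $\Gamma_gv$. No neighbor of $v$ lies in this orbit, because $Y$ is bipartite. Each of the four edges becomes shorter by at least $c_1-2\delta$. The other edges at $v$ have total weight less than $3|S|$, and each becomes longer by at most $c_1$. Since $4(c_1-2\delta)>3c_1$, this contradicts minimality.
\end{proof}

For each $g$, fix such a map $f$, and choose geodesics $I_e=[f(e^-),f(e^+)]$ equivariantly.

\begin{theorem}\label{T:average}
For every $g\in\Lambda$,
\[
T(g):=\sum_{e\in\Gamma_g\bs\cE}|I_e\cap\Gamma|\leq C\,n(g).
\]
\end{theorem}

\begin{proof}
A \textbf{marked edge} is a pair $(e,y)$ with $y\in I_e\cap\Gamma$. There are $T(g)$ orbits of marked edges. Given one, with $e=(x,s)$, write $o=f(e^-)$, $b=f(e^+)$, $\tau=d_X(o,y)$, and
\[
t(v)=(f(v)|b)_o-\tau,\qquad W(e,y)=\{v:t(v)<0\}.
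\]
Put $c_2=c_1+3\delta$. For $R\geq1$, call $(e,y)$ \textbf{$R$-regular} if $|t(v)|\geq c_2$ for all $v\in xS^R\times\{0,1\}$. In that case $e^-\in W(e,y)$ and $e^+\notin W(e,y)$. For a given $e$, each $v$ excludes at most $2c_2+1$ values of $\tau$. So all but $C(R)n(g)$ orbits of marked edges are $R$-regular.

Suppose that $t(v)\leq-c_2$ and $t(v')\geq c_2$. Write $u=f(v)$, $u'=f(v')$ and $\alpha=(u|b)_o$. Hyperbolicity gives
\[
(u|u')_o\leq\alpha+\delta,\qquad(u|y)_o\geq\alpha-\delta,\qquad(u'|y)_o\geq\tau-\delta.
\]
Therefore
\[
(u|u')_y=(u|u')_o+\tau-(u|y)_o-(u'|y)_o\leq3\delta,
\]
and $[u,u']$ passes within a fixed distance $D$ of $y$. Both $u$ and $u'$ are at distance at least $c_2$ from $y$, since $(\,\cdot\,|b)_o$ is $1$-Lipschitz. It follows that $(u'|y)_u\geq c_1$ and $(u|y)_{u'}\geq c_1$. Set
\[
A_y=\{x'\in\Gamma:d_X(y,I_{(x',s')})\leq D\text{ for some }s'\in S\}.
\]
Applying Lemma~\ref{L:balanced} with $q=y$, we obtain the following for every $R$-regular marked edge:
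\begin{enumerate}
\item[(a)] each vertex in $xS^{R-1}\times\{0,1\}$ has at least three heavy neighbors on its own side of $W(e,y)$;
\item[(b)] $\partial W(e,y)\cap xS^{R-1}\subset A_y$.
\end{enumerate}

Assume now that $T(g_j)/n(g_j)\to\infty$ for some sequence $g_j$. By \eqref{E:transport} and (X3), the sets $A_y$ associated with $g_j$ are finite, and for large $j$
\begin{equation}\label{E:tracks}
\sum_{y\in\Gamma_{g_j^{-1}}\bs\Gamma}|A_y|\leq C_2\,T(g_j),
\end{equation}
with $C_2$ independent of $j$.

Choose an orbit of marked edges for $g_j$ uniformly at random, and let $W_j=x^{-1}W(e,y)$. After passing to a subsequence, $W_j$ converges in law, for the product topology, to a random set $W$. For each $R$, the chosen marked edge is $R$-regular with probability tending to one. By (a), $W$ is almost surely a cut.

Fix a countable basis of $\bar X$. By Lemma~\ref{L:cut}, almost surely there are a rational $c>0$ and basic open sets $U_1,\dots,U_{2m(c)}$ as in Lemma~\ref{L:branch}, each containing infinitely many points of $\partial W$. There are only countably many choices. So one fixed choice works with probability $2\beta>0$.

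Take $\eta<\beta/(|S|C_2)$, and let $M$ be given by Lemma~\ref{L:branch}. For some $R$, the event
\[
|\partial W\cap U_i\cap S^{R-1}|\geq M\quad\text{for all }i
\]
has probability greater than $\beta$. This event depends on finitely many vertices. By (b), for large $j$ at least $\beta T(g_j)$ orbits of marked edges satisfy $|A_y\cap xU_i|\geq M$ for all $i$. By \eqref{E:transport}, Lemma~\ref{L:branch} and \eqref{E:tracks}, the number of such orbits is at most $|S|\eta C_2T(g_j)<\beta T(g_j)$. This is a contradiction.
\end{proof}

Define $F_g:\Gamma\to\hG$ as follows. If $f(x,0)\in\Gamma$, put $F_g(x)=f(x,0)$. Otherwise let $F_g(x)$ be the center of the horoball containing $f(x,0)$. This map is $g$-equivariant.

\begin{corollary}\label{C:F}
If $x_j\to z\in Z$, then $F_g(x_j)\to gz$. Moreover, for every $r>0$,
\[
\sum_{x\in\Gamma_g\bs\Gamma}\ \sum_{s\in S}\ell_r(F_g(x),F_g(xs))\leq C(r)\,n(g).
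\]
\end{corollary}

\begin{proof}
For the first assertion we may pass to subsequences and assume that $x_j=\gamma_jx$, with $\gamma_j\in\Gamma_g$ and $x$ fixed. Then $\gamma_j\to z$, and (X1) shows that $\gamma_j'=g\gamma_jg^{-1}$ tends to $gz$. Since $\ell_r(F_g(x),1)<\infty$ for all $r$, we have $d(\gamma_j'F_g(x),\gamma_j')\to0$. Hence $F_g(x_j)\to gz$.

For the second, apply \eqref{E:ell} to consecutive points of the sequence
\[
F_g(x),\quad f(x,0),\quad f(xs,1),\quad f(xs,0),\quad F_g(xs),
\]
and use (X2) and Theorem~\ref{T:average}.
\end{proof}

\subsection{The cusps}
We also need to compare $F_g(x)$ with the images of the parabolic points adjacent to $x$. For $y\in\Gamma$, let
\[
N_{g,r}(y)=\#\{(x,i):d_y(F_g(x),gx\xi_i)\geq r\}.
\]
For a lattice in $\Isom(\bfH)$, the number $N_{g,r}(y)$ measures how far the corresponding Hecke point lies in a cusp. We bound its moment of order $1/2$.

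\begin{theorem}\label{T:cusps}
For every $g\in\Lambda$ and $r>0$,
\[
\sum_{y\in\Gamma_{g^{-1}}\bs\Gamma}N_{g,r}(y)^{1/2}\leq C(r)\,n(g).
\]
\end{theorem}

\begin{proof}
We first show that there is $r'=r'(r)>0$ such that, for all $a,b,\zeta\in\bar X$,
\begin{equation}\label{E:drift}
\sum_{y:\ d_y(a,\zeta)\geq r/2}d_y(a,b)\leq C(r)\,(1+\ell_{r'}(a,b)).
\end{equation}
We may assume $a\neq b$ and $a\neq\zeta$. Each $y$ in the sum lies within a distance $D(r)$ of a vertex of $[a,\zeta]$, and each vertex accounts for at most $C(r)$ such $y$. By hyperbolicity, $[a,\zeta]$ consists of an initial part that stays within distance $C$ of $[a,b]$, followed by a part, possibly empty, whose $j$-th vertex is at distance at least $j-C$ from $[a,b]$. By \eqref{E:visual}, the elements $y$ near the first part satisfy $d_y(a,b)\geq r'$. Those near the second part contribute at most $C(r)\sum_je^{-\epsilon j}$. This proves \eqref{E:drift}.

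It suffices to treat one index $i$. Put
\[
h_y(x)=\max\{0,\ d_y(F_g(x),gx\xi_i)-r/2\}.
\]
The numbers $\ell_{r/2}(F_g(x),gx\xi_i)$ are finite, so \eqref{E:transport} shows that each $h_y$ has finite support. Let
\[
V(y)=\sum_{x\in\Gamma}\ \sum_{s\in S\cap P_i}|h_y(x)-h_y(xs)|.
\]
For $s\in S\cap P_i$, write $a=F_g(x)$, $b=F_g(xs)$ and $\zeta=gx\xi_i=gxs\xi_i$. Then $|h_y(x)-h_y(xs)|\leq d_y(a,b)$, and the left side vanishes unless $d_y(a,\zeta)\geq r/2$ or $d_y(b,\zeta)\geq r/2$. Hence \eqref{E:transport}, \eqref{E:drift} and Corollary~\ref{C:F} give
\[
\sum_{y\in\Gamma_{g^{-1}}\bs\Gamma}V(y)\leq C(r)\,n(g).
\]

Regard $\Gamma$ as the disjoint union of the Cayley graphs of the cosets of $P_i$. Being one-ended, $P_i$ has at least quadratic growth. By the isoperimetric inequality of \cite{CSC}, a finite subset $A$ of one coset has at least $|A|^{1/2}/C$ boundary edges. The same then holds for every finite $A\subset\Gamma$, by subadditivity of the square root. By the coarea formula, there is $t\in(0,r/2)$ such that $\{h_y>t\}$ has at most $2V(y)/r$ boundary edges. This set contains every $x$ with $d_y(F_g(x),gx\xi_i)\geq r$. So the square root of the number of such $x$ is at most $C(r)V(y)$, and the theorem follows.
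\end{proof}

\section{A rigid group is a lattice}\label{S:lattice}

We now convert the average estimates into a modulus of continuity for most elements of each double coset, and then into an invariant measure on $L/\Gamma$.

\subsection{Tame homeomorphisms}
\begin{defn}
Let $\bfM=(M_0,M_1,\dots)$ be a sequence of positive numbers. A homeomorphism $\phi$ of $Z$ is \textbf{$\bfM$-tame} if there is a map $F:\Gamma\to\hG$ such that:
\begin{enumerate}
\item[(T1)] $F(x_j)\to\phi(z)$ whenever $x_j\to z\in Z$;
\item[(T2)] $\sum_{x\in\Gamma}\sum_{s\in S}\rho(F(x),F(xs))^p\leq M_0$;
\item[(T3)] $\#\{(x,i):d(F(x),\phi(x\xi_i))\geq1/l\}\leq M_l$ for every $l\geq1$.
\end{enumerate}
\end{defn}

If $\phi$ is $\bfM$-tame and $\gamma\in\Gamma$, then so is $\phi\gamma$, with the map $x\mapsto F(\gamma x)$. For $g\in\Lambda$, let $\nu_g$ be the uniform probability measure on the finite set $\Gamma g\Gamma/\Gamma\subset L/\Gamma$.

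\begin{lemma}\label{L:mosttame}
For every $\eta>0$ there is $\bfM$ such that, whenever $\Delta(g)\leq1$, the $\bfM$-tame cosets have $\nu_g$-measure at least $1-\eta$.
\end{lemma}

\begin{proof}
Choose $y\in\Gamma_{g^{-1}}\bs\Gamma$ uniformly, and take $\phi=y^{-1}g$ and $F=y^{-1}F_g$. Condition (T1) holds by Corollary~\ref{C:F}. By \eqref{E:transport}, Lemma~\ref{L:rho} and Corollary~\ref{C:F}, the sum in (T2) has expectation at most $C$. By Theorem~\ref{T:cusps}, the square root of the $l$-th count in (T3) has expectation at most $C(l)$. By Markov's inequality, we can choose each $M_l$, $l\geq0$, so that the corresponding bound fails with probability at most $2^{-l-1}\eta$.
\end{proof}

\subsection{Continua}
The next two lemmas show that $F$ detects the position of the image of any large continuum.

\begin{lemma}\label{L:tree}
For every $c>0$ there is a finite set $E\subset\Gamma$ with the following property. For each continuum $A\subset Z$ with $\diam A\geq c$, there are elements $\gamma_w\in\Gamma$, indexed by the finite binary words, such that:
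\begin{enumerate}
\item $\gamma_\emptyset=1$ and $\gamma_{w0},\gamma_{w1}\in\gamma_wE$;
\item distinct words of the same length give distinct elements;
\item the limit set of $\{\gamma_w\}$ is contained in $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $c\leq c_0$. Let $\mathcal A$ be the space of continua in $Z$ of diameter at least $c$. It is compact in the Hausdorff metric. Write $N(A)$ for the open $c$-neighborhood of $A$ in $\hG$. We claim that there is a finite set $E$ such that each $A\in\mathcal A$ admits $\gamma_0,\gamma_1\in E$ and $A_0,A_1\in\mathcal A$ for which $\gamma_iA_i\subset A$ and
\begin{equation}\label{E:pingpong}
\gamma_0(N(A_0)\cup\{1\})\ \text{ and }\ \gamma_1(N(A_1)\cup\{1\})\ \text{ are disjoint subsets of }N(A).
\end{equation}

By compactness, it suffices to find $\gamma_0,\gamma_1$ that work for all $A'$ near a given $A$. As $A$ is uncountable, it contains distinct conical points $z_0,z_1$. Let $r=\frac12\min\{c,d(z_0,z_1)\}$. By (X1) and (X4), there are $\gamma_i\in\Gamma$ and $z_i^+\in Z$ with
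\[
d(\gamma_i^{-1}z_i,z_i^+)<c,\qquad d(\gamma_i^{-1}z_{1-i},z_i^+)>2c,\qquad\gamma_i\bigl(\bar B(z_i^+,3c)\cup\{1\}\bigr)\subset B(z_i,r).
\]
If $A'$ is close to $A$, then $\gamma_i^{-1}A'$ meets both $B(z_i^+,c)$ and the complement of $\bar B(z_i^+,2c)$. By the boundary bumping lemma, it contains a continuum $A_i\subset\bar B(z_i^+,2c)$ of diameter at least $c$. These choices satisfy \eqref{E:pingpong} for $A'$, which proves the claim.

Apply the claim to $A$, then to $A_0$ and $A_1$, and so on. Multiplying the chosen elements along each word gives $\gamma_w$ satisfying (1), and continua $A_w\in\mathcal A$ with $\gamma_wA_w\subset A$. By induction on length, \eqref{E:pingpong} shows that $\gamma_w\in\gamma_i(N(A_i)\cup\{1\})$ whenever $w$ begins with $i$. Applying this at the first place where two words differ gives (2).

Finally, suppose that $\gamma_{w_j}\to z\in Z$ and $\gamma_{w_j}^{-1}\to z^-$. Each $A_{w_j}$ has a point at distance at least $c/2$ from $z^-$. The images of these points lie in $A$ and tend to $z$ by (X1). This proves (3).
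\end{proof}

\begin{lemma}\label{L:capacity}
Given $\bfM$ and $c,r>0$, there is $N$ with the following property. If $\phi$ is $\bfM$-tame with map $F$, then all but at most $N$ elements $x\in\Gamma$ satisfy
\[
d(F(x),\phi(A))\leq r\quad\text{for every continuum }A\subset Z\text{ with }\diam(x^{-1}A)\geq c.
\]
\end{lemma}

\begin{proof}
Since $\hG$ is compact, it suffices to prove the conclusion with $\rho(F(x),\phi(A))\leq r$. Take $E$ from Lemma~\ref{L:tree} and put
\[
u(x)=\max_{\gamma\in E}\rho(F(x),F(x\gamma)).
\]
By (T2), $\|u\|_p\leq M'$ for some $M'$ depending only on $M_0$ and $E$. Choose $J\geq1$ with $M'\sum_{j\geq J}2^{-j/p}\leq r/2$. Discard those $x$ for which $u>r/(2J)$ somewhere on $\bigcup_{j<J}xE^j$. Their number is bounded in terms of $M_0$, $c$ and $r$.

Let $x$ be any other element, and apply Lemma~\ref{L:tree} to $x^{-1}A$. Let $w$ be a uniformly random infinite binary word, with prefixes $w_j$. By Lemma~\ref{L:tree}(2) and H\"older's inequality, $u(x\gamma_{w_j})$ has expectation at most $2^{-j/p}M'$. Hence
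\[
\mathbb E\sum_{j\geq0}\rho\bigl(F(x\gamma_{w_j}),F(x\gamma_{w_{j+1}})\bigr)\leq r.
\]
Also, $\gamma_{w_j}$ takes any given value with probability at most $2^{-j}$, so almost surely it leaves every finite set. Choose such a word for which the sum is at most $r$. A subsequence of $x\gamma_{w_j}$ converges to a point $z\in A$, and (T1) gives $\rho(F(x),\phi(z))\leq r$.
\end{proof}

For each $i$, fix a compact set $Q_i\subset Z\setminus\{\xi_i\}$ whose $P_i$-translates cover $Z\setminus\{\xi_i\}$. Define the \textbf{width} of a continuum $A$ by
\[
\wid_i(A)=\#\{x\in P_i:A\cap xQ_i\neq\emptyset\}.
\]

\begin{lemma}\label{L:width}
Let $A_j\subset Z$ be continua with more than one point.
\begin{enumerate}
\item If $\wid_i(A_j)$ is bounded, there are a compact $Q'\subset Z\setminus\{\xi_i\}$ and $x_j\in P_i$ with $A_j\subset x_jQ'$.
\item If $\wid_i(A_j)\to\infty$ and the maps $\phi_j$ are $\bfM$-tame, then $d(\phi_j(A_j),\phi_j(\xi_i))\to0$.
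\end{enumerate}
\end{lemma}

\begin{proof}
(1) The point $\xi_i$ is not in $A_j$, since it would be isolated there. The translates of $Q_i$ that meet $A_j$ cover it, and any two are joined by a chain of intersecting translates of bounded length. The assertion follows because $P_i$ acts properly.

(2) Let $c=d(Q_i,\xi_i)/2$. The closed $c$-neighborhood of $Q_i$ meets finitely many translates of $Q_i$. So for large $j$, every $x$ counted by $\wid_i(A_j)$ satisfies $\diam(x^{-1}A_j)\geq c$. Given $r>0$, Lemma~\ref{L:capacity} and (T3) show that for all but boundedly many of these $x$, the point $F_j(x)$ is within $r$ of both $\phi_j(A_j)$ and $\phi_j(\xi_i)$.
\end{proof}

\subsection{Tame maps are equicontinuous modulo $\Gamma$}
Fix a triple $\mathbf t=(t_1,t_2,t_3)$ of distinct points of $Z$. Write $\sep$ for the least distance between two points of a triple. We will use that every compact subset of $Z\setminus\{\omega\}$ lies in a subcontinuum of $Z\setminus\{\omega\}$. This holds because that space is connected, locally connected and locally compact.

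\begin{theorem}\label{T:equi}
For every $\bfM$ there is an equicontinuous family $\cF\subset\Homeo(Z)$ such that every $\bfM$-tame homeomorphism lies in $\cF\Gamma$.
\end{theorem}

\begin{proof}
\emph{Step 1: there is $\sigma>0$ such that each $\bfM$-tame coset contains a map $\phi$ with $\sep(\phi^{-1}\mathbf t)\geq\sigma$.}

Otherwise, by \eqref{E:visual}, there are $\bfM$-tame maps $\phi_j$ for which the centers of the ideal triangles $\phi_j^{-1}\mathbf t$ have depth tending to infinity. After multiplying on the right by elements of $\Gamma$ and passing to a subsequence, these centers lie in the horoball over one $P_i$, and $\phi_j(\xi_i)\to\omega$. We may assume $t_1,t_2\neq\omega$. Choose a continuum $B\subset Z\setminus\{\omega\}$ containing $t_1$ and $t_2$.

By Lemma~\ref{L:width}(2), the continua $\phi_j^{-1}(B)$ have bounded width. By part (1), after translating by $P_i$ they lie in a fixed compact set $Q'\subset Z\setminus\{\xi_i\}$. We obtain geodesics with both ends in $Q'$ that contain vertices $q_j\to\xi_i$. But one of the two halves of such a geodesic at $q_j$ stays at distance at least $d_X(1,q_j)/2$ from $1$. By \eqref{E:visual} its endpoint tends to $\xi_i$, a contradiction.

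\emph{Step 2: the family $\cF$ of $\bfM$-tame maps $\phi$ with $\sep(\phi^{-1}\mathbf t)\geq\sigma$ is equicontinuous.}

Otherwise there are $\phi_j\in\cF$ and $z_j,z_j'\to z$ such that $\phi_j(z_j)\to\zeta$ and $\phi_j(z_j')\to\zeta'\neq\zeta$. Call a sequence of continua $A_j$ \emph{admissible} if $\diam A_j\geq\sigma$ and $A_j$ contains $z_j$ or $z_j'$. We claim that, after passing to a subsequence, there is $\omega\in Z$ such that
\begin{equation}\label{E:omega}
d(\phi_j(A_j),\omega)\longrightarrow0\quad\text{for every admissible sequence.}
\end{equation}

\emph{Case 1: $z=x\xi_i$ is parabolic.} The continua $x^{-1}A_j$ approach $\xi_i$ and have diameter bounded below. The $P_i$-translates of a compact subset of $Z\setminus\{\xi_i\}$ have diameter tending to zero, and each stays away from $\xi_i$. So Lemma~\ref{L:width}(1) forces $\wid_i(x^{-1}A_j)\to\infty$. Part (2), applied to $\phi_jx$, gives \eqref{E:omega} with $\omega$ a limit point of $\phi_j(z)$.

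\emph{Case 2: $z$ is conical.} Take distinct $\gamma_l\to z$ as in (X4). For large $l$, the element $\gamma_l^{-1}$ maps $Z\setminus B(z,\sigma/2)$ into $B(z^-,c_0)$, and maps some neighborhood of $z$ into $B(z^+,c_0)$. Thus $\diam(\gamma_l^{-1}A_j)\geq c_0$ for all admissible sequences, once $j$ is large in terms of $l$. Given $r>0$, take $N$ from Lemma~\ref{L:capacity} with $c=c_0$, and fix $N+1$ such indices $l$. For every large $j$, one of them satisfies $d(F_j(\gamma_l),\phi_j(A_j))\leq r$ for all admissible sequences. Letting $r$ tend to zero slowly, we find $x_j\in\Gamma$ with $d(F_j(x_j),\phi_j(A_j))\to0$ for all admissible sequences. A limit point $\omega$ of $F_j(x_j)$ gives \eqref{E:omega}.

We may now assume that $\zeta$, $t_1$ and $t_2$ differ from $\omega$. Choose a continuum $B\subset Z\setminus\{\omega\}$ containing $t_1$, $t_2$ and a neighborhood of $\zeta$. For large $j$, the sequence $\phi_j^{-1}(B)$ is admissible. This contradicts \eqref{E:omega}.
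\end{proof}

\subsection{$\Gamma$ is a lattice in $L$}
To obtain compactness in $\Homeo(Z)$ we must also control inverses.

\begin{lemma}\label{L:multiplicity}
If $\cF\subset\Homeo(Z)$ is equicontinuous, there is $b(\cF)\geq1$ such that every coset $\Gamma h$ contains at most $b(\cF)$ elements of $\cF$.
\end{lemma}

\begin{proof}
Let $r=\sep(\mathbf t)/3$, and let $K$ be the compact set of triples with $\sep\geq r$. Choose a finite set $Z'\subset Z$ such that $\phi(Z')$ is $r$-dense for every $\phi\in\cF$. Each $\phi\in\cF$ then maps some triple from $Z'$ into $K$. For a given triple $\mathbf t'$, the number of $\gamma\in\Gamma$ with $\gamma h\mathbf t'\in K$ is at most $\#\{\gamma:\gamma K\cap K\neq\emptyset\}$, which is finite.
\end{proof}

\begin{proposition}\label{P:tight}
The homomorphism $\Delta$ is trivial, and the family $\{\nu_g:g\in\Lambda\}$ is tight on $L/\Gamma$.
\end{proposition}

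\begin{proof}
By Lemma~\ref{L:mosttame} and Theorem~\ref{T:equi}, for each $\eta>0$ there is an equicontinuous family $\cF_\eta\subset L$ with $\nu_g(\cF_\eta\Gamma)\geq1-\eta$ whenever $\Delta(g)\leq1$. For such $g$,
\[
\tfrac12\,n(g^{-1})\leq|\cF_{1/2}\cap\Gamma g\Gamma|\leq b(\cF_{1/2})\,n(g).
\]
So $\Delta$ is bounded away from zero. Being a homomorphism, it is trivial.

Fix $\eta$, and put $\cF=\cF_\eta$, $b=b(\cF)$, $\cF'=\cF_{\eta/b}$ and
\[
\cK=\{h\in\cF:h^{-1}\in\cF'\Gamma\}.
\]
Let $g\in\Lambda$ and $n=n(g)=n(g^{-1})$. The estimate for $g^{-1}$ shows that $h^{-1}\in\cF'\Gamma$ for all but $\eta n/b$ of the cosets $\Gamma h\subset\Gamma g\Gamma$. Hence at most $\eta n$ elements of $\cF\cap\Gamma g\Gamma$ lie outside $\cK$, and $\nu_g(\cK\Gamma)\geq1-2\eta$.

If $h\in\cK$ and $h^{-1}=h'\gamma$ with $h'\in\cF'$, then $\gamma^{-1}=hh'$ lies in the equicontinuous family $\cF\cF'$. By Lemma~\ref{L:multiplicity}, only finitely many $\gamma$ occur. Thus both $\cK$ and $\cK^{-1}$ are equicontinuous. By the Arzel\`a--Ascoli theorem, $\cK$ is relatively compact in $L$.
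\end{proof}

\begin{theorem}\label{T:lattice}
The group $L$ is locally compact, and $\Gamma$ is a lattice in $L$.
\end{theorem}

\begin{proof}
For $\Gamma$-invariant probability measures on $L/\Gamma$, define
\[
\nu*\nu'=\int_{L/\Gamma}x_*\nu'\,d\nu(x\Gamma).
\]
This is an associative product on such measures. Choose a $\Gamma$-invariant probability measure $\mu$ on the countable set $\Lambda/\Gamma$ that charges every point. Each $\mu^{*j}$ is a countable convex combination of the $\nu_g$. By Proposition~\ref{P:tight} and Prokhorov's theorem, a subsequence of $\frac1N\sum_{j=1}^N\mu^{*j}$ converges weakly to a $\Gamma$-invariant probability measure $\nu$. Convolution with $\mu$ on either side is weakly continuous, so
\[
\mu*\nu=\nu=\nu*\mu.
\]

Let $\kappa$ be a bounded continuous function on $L/\Gamma$, and put $\Psi(x\Gamma)=\int\kappa\,d(x_*\nu)$. This function is bounded and continuous. The first identity gives $\int\Psi\,d(x_*\mu)=\Psi(x\Gamma)$. With the second, we get
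\[
\int\Bigl(\int|\Psi-\Psi(x\Gamma)|^2\,d(x_*\mu)\Bigr)d\nu(x\Gamma)=\int\Psi^2\,d(\nu*\mu)-\int\Psi^2\,d\nu=0.
\]
The inner integral is continuous in $x\Gamma$, so it vanishes on the support of $\nu$. Fix $x\Gamma$ in the support. Then $\Psi(xh\Gamma)=\Psi(x\Gamma)$ for every $h\in\Lambda$ and every $\kappa$. Hence $x_*h_*\nu=x_*\nu$, that is, $h_*\nu=\nu$. By continuity, $\nu$ is $L$-invariant.

The formula $m(B)=\int|B\cap x\Gamma|\,d\nu(x\Gamma)$ defines a nonzero left-invariant Borel measure on $L$. It is finite on a neighborhood of the identity, because $\Gamma$ is discrete. Since $L$ is Polish, there are a compact set $K$ and an open set $U\supset K$ with $m(U)<2m(K)<\infty$. Choose a neighborhood $V$ of the identity with $VK\subset U$. For $v\in V$, the sets $vK$ and $K$ must meet. So $V\subset KK^{-1}$, and $L$ is locally compact. The measure $\nu$ shows that $\Gamma$ is a lattice.
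\end{proof}

\section{Structure of $L$}\label{S:structure}

We use the following consequence of the solution of Hilbert's fifth problem.

\begin{theorem}[{\cite[Theorem 3.3.3]{BM}}]\label{T:BM}
A locally compact group with no nontrivial closed amenable normal subgroup has an open subgroup of finite index of the form $G\times D$. Here $G$ is a connected, center-free, semisimple Lie group without compact factors, and $D$ is totally disconnected.
\end{theorem}

By the compression property, the orbit closure of any probability measure on $Z$ under a finite-index subgroup of $\Gamma$ contains every point mass.

\begin{lemma}\label{L:radical}
Every closed amenable normal subgroup of $L$ is trivial.
\end{lemma}

\begin{proof}
The probability measures on $Z$ fixed by such a subgroup form a nonempty closed $\Gamma$-invariant set. This set contains every point mass, so the subgroup acts trivially.
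\end{proof}

\begin{lemma}\label{L:commute}
Let $N<\Homeo(Z)$ be nontrivial and normalized by a finite-index subgroup of $\Gamma$. Then the centralizer of $N$ in $\Homeo(Z)$ is trivial.
\end{lemma}

\begin{proof}
Let $h\neq1$, and choose a nonempty open set $V$ with $hV\cap V=\emptyset$. As $Z$ is connected, there is a point $z\notin V\cup h^{-1}V$. Choose $n_0\in N$ and a nonempty open set $U$ with $n_0U\cap U=\emptyset$. By compression, some $\gamma$ normalizing $N$ maps $Z\setminus V$ into $U$. Then $n=\gamma^{-1}n_0\gamma\in N$ maps $Z\setminus V$ into $V$. So $nhz\in V$, whereas $hnz\in hV$. Thus $h$ does not commute with $n$.
\end{proof}

\begin{theorem}\label{T:structure}
The identity component $L^\circ$ is nontrivial if and only if $(\Gamma,\cP)$ is arithmetic. In that case $Z$ can be identified with $\partial\bfH$ so that $\Isom(\bfH)^\circ\leq L\leq\Isom(\bfH)$ and $\Gamma$ is an arithmetic lattice.
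\end{theorem}

\begin{proof}
If $(\Gamma,\cP)$ is arithmetic, then $\Lambda$ contains a dense subgroup of $\Isom(\bfH)^\circ$, so $L^\circ\neq1$.

Conversely, suppose that $L^\circ\neq1$. By Lemma~\ref{L:radical}, Theorem~\ref{T:BM} applies, with $G=L^\circ$. Apply Lemma~\ref{L:commute} to a simple factor of $G$. It shows that $G$ is simple and $D$ is trivial. So $L^\circ$ is open of finite index, and $\Gamma\cap L^\circ$ is a lattice in it. This lattice acts non-elementarily on the hyperbolic space $X$. Lattices in simple Lie groups of higher rank have no such action \cite{Haettel}, so $L^\circ$ has rank one.

Let $\bfH$ be its symmetric space. By Lemma~\ref{L:commute}, conjugation embeds $L$ in $\Aut(L^\circ)=\Isom(\bfH)$. A minimal parabolic subgroup $B<L^\circ$ is amenable, so it fixes a probability measure on $Z$. The $L^\circ$-orbit of this measure is compact, so it contains every point mass. Hence $Z$ is a quotient of $L^\circ/B=\partial\bfH$. Since $B$ is a maximal subgroup, $Z=\partial\bfH$. This identification is $L$-equivariant, because a point is determined by its stabilizer in $L^\circ$.

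Finally, $\Lambda\cap L^\circ$ is dense in $L^\circ$ and commensurates $\Gamma\cap L^\circ$. By Margulis's theorem \cite[Theorem 6.2.5]{Zimmer}, a lattice with dense commensurator in such a group is arithmetic.
\end{proof}

\section{Proofs of Theorems~\ref{T:main}, \ref{T:cusp} and \ref{T:manifold}}\label{S:proofs}

\subsection{Proof of Theorem~\ref{T:main}}
The first assertion is Theorem~\ref{T:lattice}. If $L$ is discrete, then $L=\Lambda$ and the lattice $\Gamma$ has finite index in it. Conversely, if $[\Lambda:\Gamma]<\infty$, then $\Lambda$ is discrete and equals $L$. If $L$ is not discrete, then either it is totally disconnected or $L^\circ\neq1$. By Theorem~\ref{T:structure}, the latter is case (3).\qed

\subsection{Proof of Theorem~\ref{T:cusp}}
(1)$\Rightarrow$(2). The lattice $\Gamma$ is commensurable with the group of integer points of an isotropic $\bbQ$-form of $\Isom(\bfH)^\circ$. Let $\mathbf T$ be a maximal $\bbQ$-split torus and $\alpha$ a simple root. Choose a nonzero rational vector $v$ in the root space of $\alpha$ such that $a=\exp v\in\Gamma$. Choose $t\in\mathbf T(\bbQ)$ with $\alpha(t)=n/m>1$. Then $t\in\Lambda$ and $ta^mt^{-1}=a^n$. The element $a$ has nontrivial image in the abelianization of the horospherical group containing it. It is therefore undistorted in its cusp subgroup, and hence in $\Gamma$.

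(2)$\Rightarrow$(3). Let $g\in\Lambda$ induce $\varphi$. Then $g^ja^{m^j}g^{-j}=a^{n^j}$ for every $j\geq1$. If there is a $g^j$-equivariant $(K,K)$-quasi-isometry of $\Gamma$, comparing stable lengths gives $n^j\leq Km^j$. This fails for large $j$.

(3)$\Rightarrow$(1). Suppose that (1) fails. We first check that $\Gamma$ is cocompact in $L$. In case (3) of Theorem~\ref{T:main}, this holds because $\cP=\emptyset$. In the other cases $L$ has a compact open subgroup $U$. Giving $U$ volume one, the covolume of $\Gamma$ is
\[
\sum_{x\in U\bs L/\Gamma}\frac1{|\Gamma\cap x^{-1}Ux|}.
\]
The denominators are bounded, so there are finitely many terms.

Choose a relatively compact set $\Omega\subset L$ of representatives for $\Gamma\bs L$. For $g\in\Lambda$, define $\Phi_g:\Gamma\to\Gamma$ by $gx\in\Phi_g(x)\Omega$. This map is $g$-equivariant. For $x\in\Gamma$ and $s\in S$,
\[
\Phi_g(x)^{-1}\Phi_g(xs)\in\Gamma\cap\Omega S\Omega^{-1},\qquad x^{-1}\Phi_{g^{-1}}(\Phi_g(x))\in\Gamma\cap\Omega^{-1}\Omega^{-1}.
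\]
Both sets are finite and independent of $g$. Hence the maps $\Phi_g$ are quasi-isometries with uniform constants, and (3) fails.\qed

\begin{remark}\label{R:kernel}
The uniform bound persists when $\Gamma$ acts on $Z$ with a finite kernel $N$. Given $\varphi:\Gamma_1\to\Gamma_2$, lift the corresponding quasi-isometry of $\Gamma/N$ on a set of representatives for $\Gamma_1\bs\Gamma$, and extend equivariantly. A connected boundary of a hyperbolic group that has no cut pair has no local cut point \cite{Bow98}. So the case $\cP=\emptyset$ gives \cite[Conjecture 1.1]{LKM}.
\end{remark}

\subsection{Proof of Theorem~\ref{T:manifold}}
(1) The pair is rigid. By Theorem~\ref{T:main}, $L$ is a locally compact second-countable group acting faithfully and continuously on a sphere. It is a Lie group by \cite{MZ,Pardon,OpenAI}. This excludes case (2) of Theorem~\ref{T:main}, and the remaining two cases give the assertion.

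(2) The group $\Gamma=\pi_1M$ is torsion-free and hyperbolic relative to its cusp subgroups, and its Bowditch boundary is the sphere at infinity of the universal cover \cite{Bow95,Bow12}. In every subgroup of finite index, the cusp subgroups are the maximal virtually nilpotent subgroups that are not virtually cyclic. Therefore every commensuration is type-preserving.

If $[\ACommen(\Gamma):\Gamma]=\infty$, part (1) realizes $\Gamma$ as an arithmetic lattice in $\Isom(\bfH)$. The aspherical manifolds $M$ and $\Gamma\bs\bfH$ are then homotopy equivalent. Conversely, the commensurator in $\Isom(\bfH)$ of an arithmetic lattice contains the lattice with infinite index, and it embeds in the abstract commensurator.\qed

\end{document}
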